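# R–EQUIVALENCE AND THE WEAK MORDELL–WEIL PROBLEM FOR CUBIC HYPERSURFACES

Claude

*Autonomous unpublished manuscript*

**Abstract.** The composition of points on a smooth cubic hypersurface $X$ descends to the set $X(k)/R$ of $R$–equivalence classes. Manin's weak Mordell–Weil problem asks whether this set is finite when $k$ is a number field. We prove that it is finite for every smooth cubic hypersurface of dimension at least four. For threefolds with integral Hessian we prove finiteness under Schinzel's hypothesis. For surfaces whose 27 lines have Galois group $W(E_6)$ we prove it under Schinzel's hypothesis and finiteness of Tate–Shafarevich groups. The proof for surfaces turns the problem into a 2–descent on Jacobians of plane quartics.

## §1. Introduction

**1.1. Composition of classes.** Let $X\subset\mathbf P^{n+1}$, $n\ge2$, be a smooth cubic hypersurface over a field $k$ of characteristic zero. Two points of $X(k)$ are *$R$–equivalent* if a chain of maps $\mathbf P^1_k\to X$ joins them. Taking the third point on a line induces a commutative operation $\circ$ on $X(k)/R$, with $a\circ(a\circ b)=b$ ([M], Chapter II).

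Kanevsky and Manin ([KM], 1.4) formulate the Mordell–Weil problem as the question of finite generation of $(X(k),\circ)$, or of its quotients by equivalence relations compatible with $\circ$. For the quotient $X(k)/R$, finite generation means finiteness. This is the analogue of the weak Mordell–Weil theorem.

The following is known. Here $A_0$ is the Chow group of zero–cycles of degree zero.

**1.2. Theorem.** *(a) If $k$ is a local field, then $X(k)/R$ is finite* [Ko1].

*Let $V$ be a smooth cubic surface with a rational point over a number field $k$.*

*(b) The group $A_0(V)$ is finite. If $\mathcal S$ is the torus with character group $\operatorname{Pic}\overline V$, evaluation of a universal torsor gives an injection $\Phi:A_0(V)\to H^1(k,\mathcal S)$* [CT].

*(c) If $V$ contains a $k$–line, then $V(k)/R$ is finite* ([TZ], together with [CTS2], Proposition 2.8.13).

In large dimension one can link two points $x,y$ through a rational point of $X\cap T_xX\cap T_yX$, as in Madore's work [Ma]. This is a cubic in $n$ variables, and the circle method [BV] provides a point when $n\ge10$. See [Z] for complete intersections of large dimension. For rationally connected varieties over number fields the finiteness question is open, and over $\mathbf Q(s,t)$ it fails already for geometrically rational surfaces [STZ].

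**1.3. Main results of the paper.** From now on $k$ is a number field. The first result is unconditional.

**1.4. Theorem.** *Let $X$ be a smooth cubic hypersurface of dimension $n\ge4$ over $k$. Then $X(k)/R$ is finite. Moreover, there is a finite set $S$ of places such that every class is open in the topology induced from $\prod_{v\in S}X(k_v)$.*

The two lowest dimensions require conjectures. Denote by **(H)** Schinzel's hypothesis; the form we use is recalled in 4.2.

**1.5. Theorem.** *Assume* **(H)**. *Then $X(k)/R$ is finite in each of the following cases.*

*(a) $X$ is a smooth cubic threefold whose intersection with its Hessian is an integral $k$–scheme.*

*(b) $X$ is a smooth cubic surface whose 27 lines have Galois group $W(E_6)$, and the Jacobians of smooth plane quartics over $k$ have finite 2–primary Tate–Shafarevich groups.*

By Hilbert's irreducibility theorem, the conditions on the Hessian and on the lines hold for 100% of cubics. We do not settle finite generation by secants and tangents alone, or finiteness for the universal equivalence, which is finer than $R$.

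In §2 we show that $R$–equivalence and rational equivalence agree for *quadruples* of points on a cubic surface. The method, moving cycles along curves, goes back to Coray [C]; see [P] for stable birationality of Hilbert schemes.

In §3 we return from quadruples to points, using the net of quadrics that Alexeev and Schreieder ([AS], §4) introduced to prove the Cassels–Swinnerton-Dyer conjecture for surfaces. This construction multiplies cycle classes by $-2$, so it appears to lose all 2–primary information. Our main observation is that a degenerate case recovers it: a point $r$ is itself a value of the construction whenever the quartic curve of tangent lines through $r$ has a divisor of odd degree.

Section 4 contains two approximation lemmas. Theorems 1.4 and 1.5(a) are proved in §5, and Theorem 1.5(b) in §6. The descent in §6 follows the method of Swinnerton-Dyer [CSS], with Selmer groups lowered one prime at a time as in [MR].

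## §2. Equivalence of zero–cycles on a cubic surface

**2.1. Notation.** In §§2–3, $K$ is any field of characteristic zero. We use three standard facts.

**(R1)** A rational map $f:Y\dashrightarrow Y'$ from a smooth projective variety to a projective variety induces a map $f_*:Y(K)/R\to Y'(K)/R$. For any arc $y(\varepsilon)\in Y(K[[\varepsilon]])$ whose generic point is in the domain of $f$, one has $f_*[y(0)]=[\lim f(y(\varepsilon))]$. If $Y'$ is smooth and $f$ makes $K(Y)$ purely transcendental over $K(Y')$, then $f_*$ is bijective. This follows by resolving $f$ and applying [CTS1], Proposition 10.

**(R2)** For a smooth projective family over $K[[t]]$ with rationally connected fibres, specialization is bijective on $R$–classes ([Ko3], Theorem 2).

**(R3)** Every $x\in X(K)$ is the value, at a regular point, of a dominant map $\mathbf A^N\dashrightarrow X$. Indeed, some dominant map $\psi$ exists [Ko2], and we may take $a\mapsto(x\circ\psi(a_0))\circ\psi(a)$ with $a_0$ general. Over a number field, the points $R$–equivalent to $x$ and close to $x$ at finitely many given places are therefore Zariski dense.

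The operation $\circ$ on classes is the one given by (R1). Put
$$Dx=x\circ x.$$
This is the class of the residual point on any tangent line at $x$. In particular $Dx=x$ if some rational line has contact of order at least three with $X$ at $x$.

Let $V$ be a smooth cubic surface and $H_m$ its Hilbert scheme of $m$ points.

**2.2. Lemma.** *The class in $H_m(K)/R$ of a subscheme depends only on its cycle $z$.*

**Proof.** Write $z=\sum m_iP_i$ and $L_i=K(P_i)$. Consider the natural rational map from $\prod R_{L_i/K}(V_{L_i})^{m_i}$ to $H_m$. Its source has a $K$–point $y$ given by the $P_i$.

Choose formal coordinates over $L_i$ at $P_i$. Gröbner degeneration joins any subscheme with cycle $z$ to a monomial one by a rational curve. A monomial subscheme is the limit of the distinct points $(a\varepsilon,b\varepsilon)$, where $(a,b)$ runs over its staircase. By (R1), its class is the image of $[y]$. Q.E.D.

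Denote this class by $\operatorname{cl}(z)$. By (R1), $\operatorname{cl}(z+z')$ depends only on $\operatorname{cl}(z)$ and $\operatorname{cl}(z')$. An effective cycle over $K(t)$ lifts to a map $\mathbf P^1\to H_m$, so all its specializations at $K$–points have the same class.

**2.3. Theorem.** *If $V(K)\ne\emptyset$, the map $H_4(K)/R\to CH_0(V)$ is injective.*

**Proof.** *Step 1: for $m\ge4$ and $p\in V(K)$, adding $p$ gives an injection $H_m(K)/R\to H_{m+1}(K)/R$.*

Blow up two general $K$–points of $V$, with exceptional curves $E,E'$, and let $h$ be the hyperplane class. We need a base point free system $\Lambda$ on the resulting del Pezzo surface whose general member is a smooth irreducible curve of genus $g$, with
$$g\le m\le\dim\Lambda-2.$$
Put $g_d=1+3d(d-1)/2$. For $d\ge2$, the system $|dh|$ has genus $g_d$ and dimension $g_d+3d-1$. It serves for $g_d\le m\le g_{d+1}-3$. For $d\ge3$, the system $|dh-2E-2E'|$ has genus $g_d-2$ and dimension $g_d+3d-7$. It serves for $m=g_d-2$ and $m=g_d-1$. Since $g_2=4$, all $m\ge4$ are covered.

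Let $\mathcal Q$ be the variety of quadruples $(C,p,A,B)$. Here $C\in\Lambda$ is smooth, $p\in C$, the divisor $A$ is effective and nonspecial of degree $m$, and $B\in|A+p|$. The two projections
$$a:\mathcal Q\dashrightarrow V\times H_m,\qquad b:\mathcal Q\dashrightarrow V\times H_{m+1}$$
are generically towers of two projective bundles: first choose $C$ through the given points, then choose the other divisor in its linear system. Hence $a_*$ and $b_*$ are bijective on a smooth projective model.

The map $a$ has a rational section with $B=A+p$. So $(p,A)\mapsto(p,A+p)$ induces a bijection on classes.

*Step 2.* Let $z,z'$ be rationally equivalent effective cycles of degree 4. Then $z+B=z'+A$, where $A$ and $B$ are the sums of the zero and polar divisors of finitely many functions on curves. The level sets of these functions give
$$\operatorname{cl}(z+A)=\operatorname{cl}(z+B)=\operatorname{cl}(z'+A).$$
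Take a smooth curve through $p$ and the support of $A$. For large $N$, the divisor $Np$ is linearly equivalent on it to $A+A'$ with $A'$ effective. Therefore $\operatorname{cl}(z+Np)=\operatorname{cl}(z'+Np)$, and Step 1 gives $\operatorname{cl}(z)=\operatorname{cl}(z')$. Q.E.D.

## §3. From quadruples to points

**3.1. The quartic of tangent lines.** Let $F=0$ be the equation of $V$, and let $V^\circ$ be the complement of the 27 lines. For $r\in V$ write
$$F(\lambda r+\mu y)=\mu\bigl(\lambda^2f_1(y)+\lambda\mu f_2(y)+\mu^2f_3(y)\bigr).$$
The equation $f_2^2=4f_1f_3$ defines a quartic $C_r$ in the plane of lines through $r$. It is the branch curve of the projection from $r$. In any characteristic other than 2, it has one node for each line of $V$ through $r$, and no other singularities.

For $r\in V^\circ$, taking the point of contact gives a morphism $C_r\to V$. We use it to regard divisors on $C_r$ as cycles on $V$.

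**3.2. Theorem.** *There is a map $\delta:H_4(K)/R\to V(K)/R$ with the following properties.*

*(a) For $z_1,\dots,z_4\in V(K)$,*
$$\delta\operatorname{cl}(z_1+z_2+z_3+z_4)=\bigl((z_1\circ z_3)\circ(z_1\circ z_4)\bigr)\circ\bigl((z_2\circ z_3)\circ(z_2\circ z_4)\bigr).$$

*(b) If $r\in V^\circ(K)$ and $Z$ is an effective divisor of degree 3 on $C_r$, defined over $K$, then $\delta\operatorname{cl}(Z+r)=[r]$.*

**Proof.** *Step 1: reduction to generic data.* Deform $F$ over $K[[t]]$ to a form with algebraically independent coefficients. By (R2) this changes neither $V(K)/R$ nor $H_4(K)/R$. Specialization respects $\circ$ and $\operatorname{cl}$.

The varieties of configurations $(F,z_1,\dots,z_4)$ and $(F,r,Z)$ are irreducible, and they are smooth over the space of smooth cubic forms. The field $K((t))$ has infinite transcendence degree over $K$. So Hensel's lemma lifts any given configuration to one that is generic over $\mathbf Q$. It therefore suffices to construct $\delta$ for generic $F$, and to check (a) and (b) for generic configurations.

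*Step 2: construction, following [AS].* Take four points spanning $\mathbf P^3$ as the coordinate points $e_i$. Let $f_{ij}$ be the coefficient of $x_i^2x_j$ in $F$. Consider the bivectors $s=(s_{ij})$, $s_{ji}=-s_{ij}$, satisfying
$$\sum_{j\ne i}f_{ij}s_{ij}=0,\qquad i=1,\dots,4.\tag{3.1}$$
These equations are unaffected by permuting or rescaling the coordinates. Where they are independent, their solutions form a $\mathbf P^1$–bundle $\mathcal P$ over an open subset of $H_4$, defined over $K$.

Let $N$ be the space of quadrics $\sum_{i<j}q_{ij}x_ix_j$, $q_{ji}=q_{ij}$, such that $\sum_jq_{ij}s_{ij}=0$ for all $i$. These four equations sum to zero. Hence $\dim N=3$ whenever the graph with edges $\{ij:s_{ij}\neq0\}$ is connected.

Let $S_1$ be the space of linear forms. Multiplication sends $N\otimes S_1$ into the 12–dimensional space of cubics that vanish at the $e_i$ and satisfy (3.1). It is an isomorphism if $N$ defines a finite scheme, since there are then no linear syzygies. Step 3 shows that this happens for general $s$. In that case $F$ comes from a unique tensor
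$$T=\sum_{i=0}^2Q_i\otimes L_i,\qquad F=\sum_{i=0}^2Q_iL_i.$$
For general data the $L_i$ are independent. The kernel of $T:K^4\to N$ is then a point of $V$. This gives a rational map $\mathcal P\dashrightarrow V$, and (R1) gives $\delta$.

*Step 3: proof of (a).* For generic $F$, the system (3.1) has a solution with $s_{12}=0$ and all other $s_{ij}$ nonzero. For such $s$, the space $N$ has the basis
$$Q_0=x_1x_2,\qquad Q_1=\frac{x_2x_3}{s_{23}}+\frac{x_3x_4}{s_{34}}+\frac{x_4x_2}{s_{42}},\qquad Q_2=\frac{x_1x_3}{s_{13}}+\frac{x_3x_4}{s_{34}}+\frac{x_4x_1}{s_{41}}.$$
These quadrics define a finite scheme. The pair $(F,s)$ is generic subject to $s_{12}=0$, so the forms $L_i$ are generic.

The line $L_1=L_2=0$ meets $V$ in three points. They are the required point $L_0=0$, a point $p_1$ with $x_1=0$, and a point $p_2$ with $x_2=0$.

On the plane $x_1=0$ we have $F=L_1Q_1+L_2x_3x_4/s_{34}$. So the line $L_1=0$ of this plane meets $V$ in $p_1$, $z_2\circ z_3$ and $z_2\circ z_4$. Thus $p_1=(z_2\circ z_3)\circ(z_2\circ z_4)$. Symmetrically, $p_2=(z_1\circ z_3)\circ(z_1\circ z_4)$. This proves (a).

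*Step 4: proof of (b).* We work over the function field $K_0$ of the variety of triples $(F,r,Z)$. Its Galois group permutes the three points of $Z$ transitively. Take these points as $e_1,e_2,e_3$, and take $r=e_4$. The tangency conditions are
$$f_{14}=f_{24}=f_{34}=0,$$
and the other coefficients are generic.

The first three equations (3.1) now involve only $s_{12},s_{13},s_{23}$. Their determinant is $f_{12}f_{23}f_{31}-f_{13}f_{21}f_{32}\neq0$. So $\mathcal P$ is a $\mathbf P^1$–bundle near $Z+r$, with fibre
$$s_{12}=s_{13}=s_{23}=0,\qquad\sum_jf_{4j}s_{4j}=0.$$
Choose a $K_0$–point of this fibre with all $s_{4j}\ne0$, and a general arc in $\mathcal P$ through it. Along the arc, $N(\varepsilon)$ tends to
$$N(0)=\langle x_2x_3,\ x_1x_3,\ x_1x_2\rangle.$$

The form $F$ contains terms $x_4^2x_j$, so it does not lie in $N(0)S_1$. Hence $T(\varepsilon)$ has a pole. Its leading coefficient $T_0$ is a nonzero linear syzygy of $N(0)$:
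$$T_0=a_1\,x_2x_3\otimes x_1+a_2\,x_1x_3\otimes x_2+a_3\,x_1x_2\otimes x_3,\qquad a_1+a_2+a_3=0.$$
Since $T_0$ is defined over $K_0$, the set of indices $i$ with $a_i=0$ is Galois stable. It is therefore empty. So $\ker T_0=e_4$, and $\ker T(\varepsilon)$ tends to $r$. By (R1), this proves (b). Q.E.D.

**3.3. Corollary.** *(a) If $x,y\in V(K)$ and $2^j(x-y)=0$ in $CH_0(V)$, then $D^{j+1}x=D^{j+1}y$ in $V(K)/R$.*

*(b) Over a number field $k$, the points $r\in V^\circ(k)$ such that $C_r$ has a $k$–rational divisor of odd degree lie in at most $|A_0(V)|$ classes.*

**Proof.** (a) In $CH_0(V)$ we have $x+y+x\circ y=h^2$. Thus $D^jx$ and $D^jy$ are rationally equivalent, and we may assume $j=0$. Fix $O\in V(K)$ and a point $x'$ in the class $x\circ O$. By 3.2(a),
$$\delta\operatorname{cl}(x'+3O)=Dx\circ D(O\circ O).$$
By 2.3, the left side depends only on the rational equivalence class of $x$. Cancel $D(O\circ O)$.

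(b) The canonical class of $C_r$ has degree 4, so $C_r$ has a divisor of degree 3. By Riemann–Roch it can be taken effective. Apply 3.2(b), 2.3 and 1.2(b). Q.E.D.

## §4. Two approximation lemmas

**4.1. Lemma.** *Let $S$ be a finite set of places, and let $\Omega\subset\prod_{v\in S}X(k_v)$ be an open set containing a rational point. If $\Omega\cap X(k)$ meets finitely many $R$–classes, then $X(k)/R$ is finite. If it meets only one, then every class is open.*

**Proof.** Let $\xi$ be a point of the closure of $X(k)$ in $\prod_{v\in S}X(k_v)$. By (R3) there is $\omega\in\Omega\cap X(k)$ such that every line $\xi_v\omega$ is transversal to $X$. Take $x\in X(k)$ very close to $\xi$, and put $y=x\circ\omega$.

Then $\xi\circ y$ is close to $\omega$. So $x'\circ y\in\Omega$ for all $x'$ in a neighbourhood of $\xi$. Since $x'=(x'\circ y)\circ y$, this neighbourhood meets no more classes than $\Omega$ does. The closure of $X(k)$ is compact, and the lemma follows. Q.E.D.

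**4.2. Schinzel's hypothesis.** We use the following consequence of **(H)**, due to Serre ([CTSD], §4). Let $p\in k[\lambda]$ be irreducible, and let $S$ be a sufficiently large finite set of places. Then there is $\lambda\in k$ such that:

- $\lambda$ is integral outside $S$;
- $\lambda$ approximates prescribed values at the finite places of $S$, and is arbitrarily large at the infinite places;
- $p(\lambda)$ is a unit outside $S$, except at no more than one place, where it is a uniformizer.

Below, the valuation of a form at a projective point is computed on a primitive vector.

**4.3. Lemma.** *Let $Z\subset\mathbf P^N_k$ be a proper closed subset. For each place $v$ let $U_v\subset\mathbf P^N(k_v)$ be open and nonempty. Suppose that, for almost all $v$, the set $U_v$ contains every point whose reduction is outside the reduction of $Z$.*

*(a) If $\operatorname{codim}Z\ge2$, some rational point lies in every $U_v$. It can be chosen in a given dense open set, and with connected fibre in a given geometrically irreducible Galois cover of that set.*

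*(b) Assume* **(H)**, *and let $Z=\{f=0\}$ with $f$ irreducible over $k$. Then some rational point lies in $U_v$ for all $v$, with at most one exception $w$. The exception lies outside any prescribed finite set, and $w(f)=1$ at the point.*

**Proof.** Choose a general rational point $P_0\notin Z$ lying in $U_v$ at the infinite places. It lies in $U_v$ for all $v$ outside a finite set $T$. Choose a general rational point $P_1$ lying in $U_v$ for $v\in T$. The line $P_0P_1$ then meets every $U_v$.

In case (a), the line misses $Z$. So for almost all $v$ all its $k_v$–points lie in $U_v$. By Bertini's theorem, the cover stays geometrically irreducible over the line. Apply Hilbert's irreducibility theorem with weak approximation [E] on the line.

In case (b), the same theorem lets us choose $P_1$ so that $f(P_1+\lambda P_0)$ is irreducible. Apply 4.2 to this polynomial. Q.E.D.

## §5. Cubic hypersurfaces of dimension at least three

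**5.1. Setup.** Let $n\ge3$ and $X(k)\ne\emptyset$. For $u\in X$, let $q_u$ be the second fundamental form. It is a quadratic form in $n$ variables, and its zeros are the lines having contact of order at least three at $u$. Let $\Sigma_i$ be the locus where $q_u$ has corank at least $i$.

The radical of $q_u$ is the kernel of the differential of the Gauss map. This map is finite, so it is generically immersive on every subvariety. Consequently $\Sigma_1\neq X$ and $\operatorname{codim}\Sigma_2\ge2$.

Choose a finite set $S$ of places, containing the infinite places and those above 6. We require that for $v\notin S$ the reduction of $X$ is smooth and has two properties:

(i) every line over the residue field $\mathbf F_v$ lies in a 3–space over $\mathbf F_v$ that cuts out a smooth surface;

(ii) every $\mathbf F_v$–point of $X$ lies on an $\mathbf F_v$–line that meets $X$ in two further distinct points, both outside $\Sigma_1$.

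In characteristic zero, a general 3–space through any given line and a general line through any given point have these properties. (If the given line lies in $X$, tangency at a fixed point of it imposes two conditions on the 3–space.) The degrees of the exceptional loci are bounded, so (i) and (ii) hold for all large $v$.

Take a general point $y\in X(k)$, and let $x_0$ be the residual point on a general rational tangent line at $y$. By (R3), choose a general point $O\in X(k)$ that is $R$–equivalent to $x_0$ on a smooth surface section of $X$.

Let $\Omega$ be the set of $(x_v)_{v\in S}$, with $x_v\ne O$, satisfying the following two conditions for each $v\in S$.

**(α)** Some smooth surface section over $k_v$ contains $O$ and $x_v$, and $\Phi(x_v-O)=0$ on it.

**(β)** Some transversal line through $x_v$ meets $X$ residually in a point $u$ over a quadratic étale algebra $L_v$, with $q_u$ nondegenerate and isotropic. If $v$ is not complex, $L_v$ is a field.

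Both conditions are open, in the point and in the auxiliary section or line. For (α), the fibres at $x_v$ of the universal torsors trivialized at $O$ form a smooth scheme over the parameter space, and a smooth map is open on local points.

The point $x_0$ satisfies (α) by construction. For (β), note that the projection from $x_0$ is a double cover near $y$, with smooth branch divisor. So there are lines arbitrarily close to $x_0y$ whose residual point $u$ is defined over a fixed quadratic field extension of $k_v$ and is close to $y$. The form $q_y$ is nondegenerate of rank at least 3, hence isotropic over every quadratic extension of a local field. The same then holds for $q_u$. Thus $x_0\in\Omega$.

**5.2. Lemma.** *For general $x\in\Omega\cap X(k)$ and all large $j$, we have $D^jx=D^jO$.*

**Proof.** *Step 1: choice of a surface.* The line $Ox$ is general. Parametrize the 3–spaces containing it by pairs of additional vectors, that is, by points of $\mathbf P^{2n+3}$. Let $Z$ be the set where the span is not a 3–space, or where the section has singularities worse than one node.

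Degenerate spans occur in codimension $n-1\ge2$. A general pencil of 3–spaces through $Ox$ is a Lefschetz pencil on a smooth cubic threefold. It is a line in the Grassmannian of such 3–spaces, and every divisor in the Grassmannian meets it. Hence $\operatorname{codim}Z\ge2$. The monodromy of the pencil on the 27 lines is $W=W(E_6)$, because its vanishing cycles span the lattice $E_6$.

Define $U_v$ by (α) for $v\in S$. For almost all $v$, let $U_v$ consist of the points reducing outside $Z$. At the remaining places let it consist of the sections with smooth reduction; these exist by (i). Lemma 4.3(a) gives a smooth surface $V$ through $O$ and $x$, with Galois group $W$, lying in every $U_v$.

*Step 2: local classes.* We claim that $2\Phi(x-O)$ vanishes at every place.

For $v\in S$ this is (α). At a place of smooth reduction the universal torsor extends over the local integers, and $\Phi(x-O)$ vanishes by Lang's theorem.

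At a place of nodal reduction, twelve lines specialize to the six lines through the node. They form a Galois stable double–six. Over an extension of degree at most two, $\operatorname{Pic}\overline V$ is therefore a permutation module. So $H^1(k_v,\mathcal S)$ is killed by 2.

*Step 3: globalization.* By Poitou–Tate duality, the locally trivial part of $H^1(k,\mathcal S)$ is dual to a subgroup of
$$H^2(W,\operatorname{Pic}\overline V)=H^1(W,\operatorname{Pic}\overline V\otimes\mathbf Q/\mathbf Z).$$
This group has no odd torsion. To see this, let $p$ be odd and let $c$ be a cocycle with values in $\operatorname{Pic}\overline V\otimes\mathbf Q_p/\mathbf Z_p$. For the simple reflection $s_i$ with root $\alpha_i$ we have $(1+s_i)c(s_i)=0$. Hence $c(s_i)=a_i\alpha_i$ with $a_i\in\mathbf Q_p/\mathbf Z_p$. The simple roots are independent and the module is divisible, so some $m$ satisfies $m\cdot\alpha_i=a_i$ for all $i$. Then $c$ is the coboundary of $m$.

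Thus $\Phi(x-O)$ is killed by a power of 2. Apply 1.2(b) and 3.3(a). Q.E.D.

**5.3. Lemma.** *Suppose that $n\ge4$, or that we are in the situation of 1.5(a). For general $x\in\Omega\cap X(k)$ we have $Dx=x$.*

**Proof.** *Step 1.* We find a line through $x$ whose residual point $u$ is defined over a quadratic field $L$ and has $q_u$ isotropic over $L$.

The lines through $x$ form $\mathbf P^n$. Define $U_v$ by (β) for $v\in S$. At any finite number of other places we may use the lines given by (ii).

Let $n\ge4$. The set $Z$ of lines meeting $\Sigma_2$ has codimension at least two. For almost all $v$, let $U_v$ consist of the lines reducing outside $Z$. For such a line, the reduction of $q_u$ at every place above $v$ has rank at least $n-1\ge3$. So $q_u$ is isotropic there by Hensel's lemma. Now apply 4.3(a) and the Hasse–Minkowski theorem over $L$. Condition (β) ensures that $L$ is a field and that $q_u$ is nondegenerate.

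Let $n=3$. Let $f$ be the resultant of the Hessian and the residual quadratic form on a line through $x$. Its divisor is the push–forward of $\Sigma_1$ under the projection from $x$. For general $x$ this projection is birational on $\Sigma_1$, so $f$ is irreducible. At almost all places where $v(f)\le1$, the value of $f$ is, up to a unit, the norm of the Hessian at $u$.

Apply 4.3(b). Outside $S$, the ternary form $q_u$ has nondegenerate reduction at all places of $L$ but at most one. It is therefore isotropic at all places but at most one. By Hilbert reciprocity and Hasse–Minkowski, it is isotropic over $L$.

*Step 2.* By Step 1, $Du=u$ in $X(L)/R$. The map $R_{L/k}X_L\dashrightarrow X$, $u\mapsto u\circ\bar u$, induces a map $\tau:X(L)/R\to X(k)/R$ with $\tau(u)=x$.

Choose a smooth plane section containing our line. Let $u'$ and $x'$ be the residual points of its tangents at $u$ and $x$. The group law on this cubic curve gives $u'\circ\bar u'=x'$. Therefore
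$$x=\tau(u)=\tau(Du)=\tau(u')=x'=Dx\quad\text{in }X(k)/R.$$
Q.E.D.

**5.4. Proof of Theorems 1.4 and 1.5(a).** For general $x,x'\in\Omega\cap X(k)$ and large $j$, the two lemmas give
$$x=D^jx=D^jO=D^jx'=x'\quad\text{in }X(k)/R.$$
By (R3), all of $\Omega\cap X(k)$ lies in one class. Apply 4.1. Q.E.D.

## §6. Cubic surfaces: descent on the quartic of tangent lines

**6.1. Setup.** Let $V$ be as in 1.5(b), with $V(k)\neq\emptyset$. Let $k_1$ be the splitting field of its lines, so that $\operatorname{Gal}(k_1/k)=W$. Let $g$ be a form of degree 9 cutting out the 27 lines.

Put $M=K_V^\perp/2K_V^\perp=E_6/2E_6$. This is an irreducible $W$–module. For $r\in V^\circ$ let $J_r$ be the Jacobian of $C_r$. Restriction of line bundles to $C_r$ gives an isomorphism $M\cong J_r[2]$ ([DO], Chapter IX). So *the 2–torsion of $J_r$ does not depend on $r$*, and neither does its Weil pairing.

For $r\in V^\circ(k_v)$, let $B_v(r)\subset H^1(k_v,M)$ be the image of $J_r(k_v)$ under the Kummer map. By Tate duality it is its own annihilator. It is locally constant in $r$, by Krasner's lemma. For almost all $v$, if $v(g(r))=0$, then $B_v(r)$ is the unramified subgroup $H^1_{nr}$.

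**6.2. Lemma.** $H^1(W,M)=0$.

**Proof.** Removing the branch node of the extended Dynkin diagram gives a subgroup $W(A_2)^3$. Its normal subgroup $(\mathbf Z/3)^3$ has no invariants in $M$. So we may assume that a given cocycle $c$ vanishes on all simple reflections except the reflection $s$ at the branch node. Let $\alpha$ be the root of $s$.

For a neighbouring root $\alpha'$ with reflection $s'$, the relation $(ss')^3=1$ forces $c(s)\in\langle\alpha,\alpha'\rangle$. Using two neighbours, we get $c(s)\in\{0,\alpha\}$. The form on $M$ is nondegenerate, so $c$ is the coboundary of a vector orthogonal to the other five simple roots. Q.E.D.

**6.3. Lemma.** *There are hyperplanes $M_\ell\subset M$, indexed by the lines, with $\bigcap M_\ell=0$, such that the following holds for almost all $v$. Let $r\in V(k_v)$ satisfy $v(g(r))=1$.*

*(a) The group $B_v(r)\cap H^1_{nr}$ has index at most 2 in both $B_v(r)$ and $H^1_{nr}$.*

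*(b) Suppose that $v$ splits completely in $k_1$ and that $r$ reduces to a point of $\ell$. Then every unramified $a\in B_v(r)$ satisfies $a(\mathrm{Frob}_v)\in M_\ell$.*

**Proof.** Remove from $V$ the points lying on two lines. Over the rest, the generalized Jacobians of the $C_r$ form a semiabelian scheme. Its 2–torsion is étale and separated, so over $k_1$ it is an open subscheme of the constant group $M$. Along a line $\ell$ its fibres have order $2^5$, so they equal a fixed hyperplane $M_\ell$. The intersection of the $M_\ell$ is a proper $W$–submodule, hence zero. This description persists modulo almost all primes.

The equation of $C_r$ has degree 2 in $r$, and it is a quartic form on the rank three bundle $\mathcal O^4/\mathcal O(-1)$. The discriminant of a ternary quartic has degree 27 and weight 36. So the discriminant of $C_r$ is a section of $\mathcal O_V(54-36)=\mathcal O_V(18)$. It vanishes exactly on the lines, which are conjugate. Hence it is a constant multiple of $g^2$.

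If $v(g(r))=1$, then $r$ reduces to a point on exactly one line. The reduction of $C_r$ is irreducible, with one node of thickness 2. The Néron model of $J_r$ therefore has component group $\mathbf Z/2$. Let $J^0$ be its identity component.

Integral points of $J^0$ become 2–divisible over the maximal unramified extension, so their Kummer classes are unramified. They form a subgroup of index at most 2 in $J_r(k_v)$. Since $|B_v(r)|=|H^1_{nr}|$, this proves (a).

In (b), $a(\mathrm{Frob}_v)=\mathrm{Frob}_v(Q)-Q$ for a point $Q$ of $J_r$ over an unramified extension. Frobenius acts trivially on $\mathbf Z/2$. So this difference lies in $J^0[2]=M_\ell$. Q.E.D.

**6.4. Local solubility.** The reduction of $C_r$ at an odd place of good reduction of $V$ has at most three nodes. So it is geometrically irreducible, or it is the union of a line and an irreducible cubic. If the residue field is large, it has a smooth rational point. Hence there is a finite set $S_0$, containing the infinite places, such that $C_r(k_v)\ne\emptyset$ for all $v\notin S_0$ and all $r\in V^\circ(k_v)$.

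Let $\Omega\subset\prod_{v\in S_0}V^\circ(k_v)$ be the open set where $C_{r_v}(k_v)\neq\emptyset$ for all $v\in S_0$. It contains a rational point, namely the residual point of a general rational tangent line.

**6.5. Lemma.** *For every $x\in\Omega\cap V(k)$ there is a rational map $\rho:\mathbf P^2\dashrightarrow V$ over $k$ such that:*

*(a) its values at rational points are $R$–equivalent to $x$, and one of them lies in $\Omega$;*

*(b) the divisors $\rho^*\ell$ are 27 distinct geometrically integral curves.*

**Proof.** Let $u\in V(k)$ be general. Let $\nu_u:\mathbf P^1\to V$ be the normalization of the tangent section at $u$, and put $\gamma_1=x\circ\nu_u$. By (R3), choose a general $u'$ that is $R$–equivalent to $u$ and close to $u$ at $S_0$. Put $\gamma_2=\nu_{u'}$, and define
$$\rho(s,t)=\gamma_1(s)\circ\gamma_2(t)$$
on $\mathbf P^1\times\mathbf P^1$. The class of its values is $(x\circ Du)\circ Du'=x$. If $\gamma_2(t)$ is close to a general point $\nu_u(s)$, then $\rho(s,t)$ is close to $x$. This gives (a).

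Let $\pi_\ell:V\to\mathbf P^1$ be the conic bundle attached to $\ell$. For general $y$, composition with $y$ exchanges $\ell$ and the conic of $\pi_\ell$ through $y$. So the pullback of $\ell$ under $(y,y')\mapsto y\circ y'$ is the reduced divisor $\pi_\ell(y)=\pi_\ell(y')$. Therefore $\rho^*\ell$ is the fibre product of $\pi_\ell\gamma_1$ and $\pi_\ell\gamma_2$.

The first map is nonconstant, because the class of a curve defined over $k$ is a multiple of the hyperplane class. The second map has degree two. For general $u'$ its branch points avoid those of the first. Indeed, the planes not transversal to a fixed conic form a hypersurface of degree at most two, whereas the dual surface of $V$ is irreducible of degree 12. So the fibre product is a smooth double cover of $\mathbf P^1$ with nonempty branch locus, and it is geometrically integral.

If two of these curves coincided, $\rho$ would contract that curve to a point $p=\ell\cap\ell'$. The image of $\gamma_2$ would then be the image of $p\circ\gamma_1$, which is false for general $u'$.

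Finally, pass to $\mathbf P^2$ by blowing up a general rational point and contracting the two rulings through it. This adds no component to any $\rho^*\ell$. Q.E.D.

**6.6. Proof of Theorem 1.5(b).** Fix $x\in\Omega\cap V(k)$ and $\rho$ as in 6.5. Write $\rho$ using coprime forms, and put $f=g(\rho)$. The Galois group is transitive on the lines, so $f$ is irreducible over $k$. For almost all $v$, if $v(f(t))\le1$, then $\rho$ is regular at the reduction of $t$, and $v(g(\rho(t)))=v(f(t))$.

Take a finite set $S\supset S_0$ containing all places excluded so far. Enlarge it so that $f$ takes unit values at every $v\notin S$. For $v\in S$, choose a nonempty open set $U_v\subset\mathbf P^2(k_v)$ on which $f\ne0$ and $B_v(\rho(t))$ has a constant value $B_v$. For $v\in S_0$, we also require that $C_{\rho(t)}(k_v)\neq\emptyset$ on $U_v$; this is possible by 6.5(a).

Consider the finite group
$$N(S)=\{a\in H^1(k,M):\ a_v\in B_v\text{ for }v\in S,\quad a_v\in H^1_{nr}\text{ for }v\notin S\}.$$

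*Step 1: after enlarging $S$, we have $N(S)=0$.*

Let $0\ne a\in N(S)$. By 6.2, the restriction of $a$ to $\operatorname{Gal}(\bar k/k_1)$ is a nonzero homomorphism. By 6.3, one of its values lies outside some $M_\ell$. Chebotarev's theorem gives arbitrarily large primes $q$, split completely in $k_1$, with $a(\mathrm{Frob}_q)\notin M_\ell$.

For large $q$, the geometrically integral curve $\rho^*\ell$ has a smooth $\mathbf F_q$–point lying on none of the other 26 curves. Lift it to a point $t_q$ with $q(f(t_q))=1$. Let $U_q$ be a small neighbourhood of $t_q$, and put $B_q=B_q(\rho(t_q))$. By 6.3,
$$a_q\notin B_q,\qquad H^1_{nr}=(B_q\cap H^1_{nr})+\langle a_q\rangle.$$

Let $b\in N(S\cup\{q\})$. The local pairings of $a$ and $b$ vanish at all places other than $q$. By reciprocity, the pairing vanishes at $q$ as well. Since $b_q\in B_q$, the class $b_q$ is also orthogonal to $B_q\cap H^1_{nr}$. It is therefore orthogonal to all of $H^1_{nr}$, and so it is unramified.

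Thus $N(S\cup\{q\})\subset N(S)$, and the smaller group does not contain $a$. Finitely many such steps give $N(S)=0$.

*Step 2: a Jacobian with small Selmer group.* For $v\notin S$, let $U_v$ be the set where $f$ is a unit. By 4.3(b), there is $t\in\mathbf P^2(k)$ lying in all the $U_v$, except possibly at one place $w\notin S$ where $w(f(t))=1$. Put $r=\rho(t)$.

The elements of the 2–Selmer group of $J_r$ that are unramified at $w$ lie in $N(S)=0$. By 6.3(a),
$$\dim_{\mathbf F_2}\operatorname{Sel}_2(J_r)\le1.$$

*Step 3: a divisor of odd degree.* The curve $C_r$ has points over every completion of $k$. By Poonen and Stoll ([PS], Corollary 12), the Cassels–Tate pairing of $J_r$ is then alternating. The 2–primary part of the Tate–Shafarevich group is finite by assumption, so its 2–torsion has even dimension. By Step 2, the 2–primary part is zero.

The torsor $\operatorname{Pic}^1(C_r)$ is everywhere locally trivial, and the canonical class shows that it is killed by 4. It therefore has a rational point. The obstruction to representing this point by a rational divisor lies in $\operatorname{Br}k$. It vanishes at every place, because $C_r$ has local points. So $C_r$ has a rational divisor of degree one.

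Since $x$ is $R$–equivalent to $r$, Corollary 3.3(b) shows that $\Omega\cap V(k)$ meets at most $|A_0(V)|$ classes. Lemma 4.1 completes the proof. Q.E.D.

**6.7. Questions.** (1) Can the hypothesis on the Galois group be removed? It was used to obtain a single exceptional prime $w$, and to make $N(S)$ vanish.

(2) In the situation of Theorem 1.4, is the quotient of $X(k)$ by the universal equivalence also finite?
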